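\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\W{{\mathcal W}}
\def\U{{\mathcal U}}
\def\M{{\mathcal M}}
\def\D{{\mathcal D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title{A note on linear 3-webs: Gronwall's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Gronwall's conjecture of 1912: a diffeomorphism that carries a
non-hexagonal planar 3-web of straight lines to another web of straight lines
is a projective transformation. The proof covers real $C^\infty$ webs and
holomorphic webs. Earlier work bounded the number of projectively inequivalent
linearizations by a constant, and settled some special classes of webs.

We also prove that in the real plane no differentiability is needed: the
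conclusion holds for continuous webs and arbitrary homeomorphisms.

The two theorems rest on one criterion for a function of two variables to have
the form $h(\varphi(x)+\psi(y))$.
\end{abstract}

\noindent {\bf AMS classification.} 53A60, 12H05.

\section{Introduction}

A map between plane domains that sends all lines to lines is projective. This
paper concerns maps that are only known to do so for three families of lines.
We treat smooth maps first and continuous maps second. The algebraic ingredient
behind both results is Theorem~\ref{core} below.

\paragraph{Smooth maps between linear webs.}
Throughout, \emph{smooth} means $C^\infty$ over $\R$ and holomorphic over $\C$.

\begin{defi}
Let $\U$ be a connected open subset of $\R^2$ or $\C^2$. A \emph{linear 3-web}
on $\U$ assigns to each $p\in\U$ three distinct lines
$\ell_1(p),\ell_2(p),\ell_3(p)$ through $p$, depending continuously on $p$, so
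that $\ell_i$ is constant on the connected component of $\ell_i(p)\cap\U$ that
contains $p$. These components are the \emph{leaves} of the $i$th family. An
\emph{equivalence} of two webs is a homeomorphism between their domains that
maps the leaves of each family onto the leaves of the corresponding family.

The web is \emph{smooth} if the $\ell_i$ are smooth. A smooth web is
\emph{hexagonal} if near every point there are smooth functions
$\varphi_1,\varphi_2,\varphi_3$ without critical points, with $\varphi_i$
constant on the leaves of the $i$th family, such that
$\varphi_1+\varphi_2+\varphi_3=0$.
\end{defi}

Graf and Sauer~\cite{GS} proved that a smooth linear 3-web is hexagonal if and
only if, locally, its lines belong to a (possibly reducible) cubic curve in the
dual plane. Hexagonal webs have many equivalences that are not projective. For
instance, $(u,v)\mapsto(e^u,e^v)$ sends the level lines of $u$, $v$, and $u-v$
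to lines.

Gronwall~\cite{Gr} conjectured that these are the only exceptions. His setting
was nomography, where an equation in three variables is represented by three
curved scales, the solutions being the collinear triples of points. In this
dual language the conjecture says that an equation has at most one such chart,
up to projective transformations, unless it can be brought to the form
$\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0$. See \cite{BB,PP} for background.

The work of Bol~\cite{Bol} and Bor\r{u}vka~\cite{Bor} bounds the number of
projectively inequivalent linear forms of a non-hexagonal web by $17$ and $16$,
and Vaona~\cite{Va} gave the bound $11$. Grifone, Muzsnay, and Saab~\cite{GMS},
and Goldberg and Lychagin~\cite{GL}, obtained the bound $15$ from criteria for
linearizability. Wang~\cite{Wa} proved the conjecture for webs whose curvature
vanishes to sufficiently high order at a point. Agafonov proved it for webs with
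an infinitesimal symmetry~\cite{Ag1} and for webs in which two of the families
are pencils~\cite{Ag2}. As far as we know, the general case has remained open.
Our first result settles it.

\begin{theorem}\label{smooth}
Let $\Phi$ be a smooth equivalence, with smooth inverse, between two smooth
linear 3-webs in $\R^2$ or in $\C^2$. Then either $\Phi$ is the restriction of a
projective transformation, or the webs are hexagonal.
\end{theorem}

We prove this in Section~\ref{sec:smooth}.

\paragraph{Continuous maps between linear webs.}
Neither the notion of a linear web nor that of an equivalence involves
derivatives, whereas the bounds above come from differential invariants of high
order. Our second result removes all differentiability assumptions in the real
case.

\begin{theorem}\label{cont}
Let $\Phi$ be an equivalence between two linear 3-webs in $\R^2$, and suppose
that $\Phi$ is not the restriction of a projective transformation. Then $\Phi$
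and both webs are real-analytic, the webs are hexagonal, and the lines of each
web belong to a single cubic curve in the dual plane.
\end{theorem}

Section~\ref{sec:cont} deduces this from Theorem~\ref{smooth}.

\paragraph{The main tool.}
Label the leaves of the three families by parameters $x,y,z$. The web is then
described by a function $z=\rho(x,y)$, and it is hexagonal exactly when locally
$\rho(x,y)=h(\varphi(x)+\psi(y))$. This is also the exceptional form in the
theorem of Elekes and Szab\'o~\cite{ES,RSdZ}. We detect it by the test that
Raz~\cite{Raz} uses for distances on algebraic curves. One forms the map
\begin{equation}\label{T}
T(x,\tilde x,y,\tilde y)=
\big(\rho(x,y),\,\rho(x,\tilde y),\,\rho(\tilde x,y),\,\rho(\tilde x,\tilde y)\big)
\end{equation}
and its Jacobian matrix $J_T$. If $\det J_T$ vanishes identically, then $\rho$
has the additive form. (In web geometry this vanishing is Reidemeister's closure
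condition.) If it does not, then the four values vary independently, and in
\cite{Raz} this is the case in which few distances can coincide.

Our function $\rho$ need not be algebraic, and we do not use the counting
theorem of Elekes and Szab\'o. We measure coincidences by transcendence degree
instead. To the $i$th family we attach the field $K_i$ generated by the
coefficients of its lines, the coefficients of their images, and all their
derivatives. If $\Phi$ is not projective, then any two of these fields generate
a field containing the third. We show that this is compatible with
$\det J_T\ne0$ only if the $K_i$ are function fields of algebraic curves, and
that case can be handled directly.

The resulting statement resembles Weierstrass's theorem on functions with an
addition formula. The use of K\"ahler differentials in its proof is modelled on
Ax's proof of Schanuel's conjecture for power series~\cite{Ax}.

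\section{Preliminary results}\label{sec:pre}

\subsection{Maps that send some lines to lines}

Let $\Phi=(U,V)$ be a smooth map in the variables $(u,v)$. At each point
consider the cubic form
$$
C_\Phi(w):=\det\big(D\Phi(w),\,D^2\Phi(w,w)\big).
$$
We write $C_\Phi(1,m)=c_3m^3+c_2m^2+c_1m+c_0$. The $c_j$ are polynomials in the
first and second derivatives of $U$ and $V$. The roots of $C_\Phi$ are the
classical \emph{characteristic directions} of $\Phi$; see \cite{Bor}.

\begin{lemma}\label{cubic}
Let $\Phi$ be a smooth map with nonvanishing Jacobian on a connected open set.\\
(a) If $\Phi$ sends a segment through $p$ with direction $w$ into a line, then
$C_\Phi(w)=0$ at $p$.\\
(b) If $C_\Phi$ is the zero form at every point, then $\Phi$ is projective.\\
(c) If $\Phi$ sends three segments through $p$, with distinct finite slopes
$m_1,m_2,m_3$, into lines, and $C_\Phi$ is not the zero form at $p$, then
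$c_3\neq 0$ at $p$ and
\begin{equation}\label{vieta}
m_1+m_2+m_3=-c_2/c_3 .
\end{equation}
\end{lemma}

\begin{proof}
The number $C_\Phi(w)$ is the determinant of the velocity and the acceleration
of $t\mapsto\Phi(p+tw)$ at $t=0$. This gives (a). It also shows that in (b) every
segment is sent into a line, so (b) is the local form of the fundamental theorem
of projective geometry. In (c), a nonzero polynomial of degree at most three has
the three distinct roots $m_1,m_2,m_3$.
\end{proof}

\begin{lemma}\label{spread}
Let $\Phi$ be an equivalence of linear 3-webs, holomorphic in the complex case.
If $\Phi$ agrees with a projective transformation $\pi$ on a nonempty open set,
then $\Phi=\pi$ on its whole domain $\U$.
\end{lemma}

\begin{proof}
In the complex case this is the identity theorem. In the real case let $O$ be
the set of points near which $\Phi=\pi$, and suppose that $O\ne\U$. Since $\U$
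is connected, some open disc contained in $O$ has a boundary point
$p\in\U\setminus O$. At least two of the leaves through $p$, say those of the
first two families, enter the disc. The same is true for all points $q$ near
$p$. The images of these two leaves lie on $\pi(\ell_1(q))$ and
$\pi(\ell_2(q))$, so $\Phi(q)=\pi(q)$. Hence $p\in O$, a contradiction.
\end{proof}

Given an equivalence $\Phi$ and a point $p$, we use the following \emph{standard
coordinates at $p$}. Choose affine coordinates $(u,v)$ and $(U,V)$ in the two
planes so that $p$ and $\Phi(p)$ are the origins and none of the six leaves
through them is vertical. The $i$th leaf through a point near $p$, and its
image, have equations
$$
v=m_iu+x_i,\qquad V=M_iU+X_i .
$$
We regard $x_i$ as a function of the point. It determines the leaf, so
$m_i,M_i,X_i$ are functions of the single variable $x_i$, and a prime denotes
the derivative in this variable. For $i\ne j$ we have
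\begin{equation}\label{meet}
u=\frac{x_j-x_i}{m_i-m_j},\qquad v=m_iu+x_i,\qquad
U=\frac{X_j-X_i}{M_i-M_j},\qquad V=M_iU+X_i .
\end{equation}

\subsection{Differentials and constants}

For fields $E\subset F$ of characteristic zero, let $\Omega_{F/E}$ be the
$F$-vector space of K\"ahler differentials, and put $\Omega_F:=\Omega_{F/\C}$.
We write $\delta f$ for the K\"ahler differential of $f$, which must not be
confused with its ordinary differential. Elements of $F$ are algebraically
independent over $E$ if and only if their differentials are linearly independent
in $\Omega_{F/E}$, and a transcendence basis gives a basis of $\Omega_{F/E}$;
see \cite[Chapter 16]{Eis}.

A $\C$-linear derivation $D$ of $F$ can be contracted with a form
$\omega=\sum a_k\,\delta b_k\in\Omega_F$ and with its exterior derivative. We
denote the results by
\begin{equation}\label{contract}
\omega(D):=\sum a_k\,Db_k,\qquad
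\nabla_D\,\omega:=\sum\big((Da_k)\,\delta b_k-(Db_k)\,\delta a_k\big).
\end{equation}
It is immediate that $(\nabla_D\omega)(D)=0$, and that
\begin{equation}\label{leibniz}
\nabla_D(f\omega)=(Df)\,\omega+f\,\nabla_D\omega
\qquad\text{whenever }\omega(D)=0 .
\end{equation}

We also need a standard fact of differential algebra (see \cite{Kol}).

\begin{lemma}\label{const}
Let $D$ be a derivation of a field $F$, and let $E$ and $K$ be subfields
containing $\C$. Suppose that $D$ vanishes on $E$, that $DK\subset K$, and that
the kernel of $D$ on $K$ is $\C$. Then elements of $K$ that are algebraically
independent over $\C$ are algebraically independent over $E$.
\end{lemma}

\begin{proof}
By passing to monomials, it suffices to prove this for linear independence.
Take a shortest nontrivial relation $\sum_{k=1}^n e_kf_k=0$, with $e_k\in E$ and
with $f_k\in K$ linearly independent over $\C$. Then $n\ge2$ and all $e_k$ are
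nonzero. Dividing by $f_1$, we may assume that $f_1=1$. Then
$Df_2,\ldots,Df_n$ are linearly independent over $\C$, and
$\sum_{k\ge2}e_k\,Df_k=0$ is a shorter relation.
\end{proof}

\subsection{A criterion for the additive form}

We work with formal power series, so as to treat the $C^\infty$ and holomorphic
cases together. Let $\M$ be the field of fractions of $\C[[x,y]]$. Let
$\rho\in\C[[x,y]]$ satisfy $\rho(0,0)=0$ and $\rho_x(0,0)\rho_y(0,0)\ne0$, and
put
$$
x_1=x,\qquad x_2=y,\qquad x_3=\rho(x,y).
$$
Any two of $x_1,x_2,x_3$ are formal coordinates. For $i=1,2,3$, let
$K_i\subset\C((x_i))\subset\M$ be a field generated over $\C$ by $x_i$, by
finitely many power series in $x_i$, and by all derivatives of these series. It
is closed under $\partial_i:=d/dx_i$. We write $K_iK_j$ for the subfield of $\M$
generated by $K_i$ and $K_j$.

For $i\ne j$ the fields $K_i$ and $K_j$ are linearly disjoint over $\C$. Indeed,
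if $\sum_k f_k(x_i)g_k(x_j)=0$ and the $f_k$ are linearly independent over $\C$,
then comparing coefficients of powers of $x_j$ shows that all $g_k$ vanish.

\begin{theorem}\label{core}
Suppose that $K_1K_2=K_1K_3=K_2K_3$. Then there are nonzero Laurent series $f,g$
such that
$$
\frac{\rho_x(x,y)}{\rho_y(x,y)}=\frac{f(x)}{g(y)} .
$$
\end{theorem}

For the rest of this section we assume the hypothesis of the theorem, and denote
the common field by $L$. The hypothesis is symmetric in the three indices. The
proof takes three lemmas.

\begin{lemma}\label{finite}
The fields $K_i$ are finitely generated over $\C$, and they have the same
transcendence degree $d\ge1$.
\end{lemma}

\begin{proof}
Since $K_3\subset K_1K_2$, there is a finitely generated extension
$K_2^*\subset K_2$ of $\C$ such that $K_1K_2^*$ contains $\rho$ and the finitely
many series that define $K_3$. The field $K_1K_2^*$ is closed under
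$\partial_x$, and $\partial_3$ is the restriction of $\rho_x^{-1}\partial_x$ to
$K_3$. Hence $K_3\subset K_1K_2^*$, and so
$$
K_2\subset K_1K_3\subset K_1K_2^* .
$$
Each $b\in K_2$ therefore satisfies $b\sum a_kb_k=\sum a_kb_k^*$, where the
$a_k\in K_1$ are linearly independent over $\C$, the $b_k,b_k^*$ lie in $K_2^*$,
and some $b_k$ is nonzero. Linear disjointness gives $bb_k=b_k^*$ for all $k$.
Thus $K_2=K_2^*$.

By symmetry all three fields are finitely generated. If $d_i$ are their
transcendence degrees, then $L$ has transcendence degree $d_i+d_j$ for all
$i\neq j$, so the $d_i$ are equal. They are positive because $x_i\in K_i$.
\end{proof}

The union of transcendence bases of $K_i$ and $K_j$ is a transcendence basis of
$L$. We may thus regard $\Omega_{K_i}$ as a subset of $\Omega_L$, and
$\Omega_L=L\Omega_{K_i}\oplus L\Omega_{K_j}$ for $i\ne j$. Define
$$
N_i:=\{\omega\in\Omega_{K_i}\mid \omega(\partial_i)=0\}.
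$$
This space has dimension $d-1$ over $K_i$, and it contains
$\delta a-(\partial_ia)\,\delta x_i$ for every $a\in K_i$.

\begin{lemma}\label{relations}
The space $N_3$ has a basis over $K_3$ each of whose elements has the form
$\omega_1+\omega_2$, with $\omega_1\in N_1$ and $\omega_2\in N_2$.
\end{lemma}

\begin{proof}
We may assume that $d\ge2$. Let $\D:=L\partial_x+L\partial_y$. This is the set
of derivations in $\M\partial_x+\M\partial_y$ that map $L$ into itself, so it
does not depend on which two of the $x_i$ serve as coordinates. Let
$$
N:=\{\omega\in\Omega_L\mid\omega(D)=0\text{ for all }D\in\D\},
$$
a space of dimension $2d-2$ over $L$. By the chain rule, each $D\in\D$ acts on
$K_i$ as $(Dx_i)\,\partial_i$. Hence $N_i\subset N$, and by counting dimensions,
\begin{equation}\label{three}
N=LN_1\oplus LN_2=LN_1\oplus LN_3=LN_2\oplus LN_3 .
\end{equation}
For the same reason, \eqref{contract} gives
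\begin{equation}\label{chain}
\nabla_D\,\omega=(Dx_i)\,\nabla_{\partial_i}\omega
\qquad\text{for }\omega\in N_i,\ D\in\D,
\end{equation}
where $\nabla_{\partial_i}\omega\in N_i$. By \eqref{leibniz}, each $LN_i$ is
therefore preserved by each $\nabla_D$. Call $\omega\in N$ \emph{horizontal} if
$\nabla_D\omega=0$ for all $D\in\D$.

We claim that $N_1$ has a horizontal basis. The projection $N\to LN_1$ with
kernel $LN_3$ commutes with $\nabla_{\partial_x}$, and by \eqref{three} it maps
$LN_2$ isomorphically onto $LN_1$. By \eqref{chain}, $\nabla_{\partial_x}$
vanishes on $N_2$. Projecting a basis of $N_2$, we get a basis of $LN_1$ over
$L$ on which $\nabla_{\partial_x}$ vanishes.

Let $e$ be a basis of $N_1$, written as a row, and define the matrix $A$ over
$K_1$ by $\nabla_{\partial_1}e=eA$. The basis just found is $eY$, where
$Y\in GL_{d-1}(L)$ and
\begin{equation}\label{ode}
\partial_xY+AY=0 .
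\end{equation}
We now specialize the elements of $K_2$ that occur in $Y$ to complex numbers.
The entries of $Y$ and $1/\det Y$ lie in a ring $R=(K_1\otimes_\C S)[1/q]$,
where $S\subset K_2$ is a finitely generated $\C$-algebra and $q$ is a nonzero
element of $K_1\otimes_\C S$. Write $q=\sum a_k\otimes s_k$, with the $a_k$
linearly independent over $\C$ and $s_1\neq0$. By the Nullstellensatz, some
$\C$-algebra homomorphism $S\to\C$ is nonzero at $s_1$. It induces a
$K_1$-algebra homomorphism $R\to K_1$, which commutes with $\partial_x$ because
$\partial_x$ vanishes on $S$. The image $Y_0$ of $Y$ lies in $GL_{d-1}(K_1)$ and
satisfies \eqref{ode}. So $eY_0$ is a basis of $N_1$ on which
$\nabla_{\partial_1}$ vanishes, and by \eqref{chain} it is horizontal. This
proves the claim.

By symmetry, $N_2$ and $N_3$ also have horizontal bases. Let $\omega$ belong to
the horizontal basis of $N_3$. By \eqref{three}, it is a unique $L$-linear
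combination of the horizontal bases of $N_1$ and $N_2$. Applying $\nabla_D$ and
using \eqref{leibniz}, we see that every coefficient is annihilated by
$\partial_x$ and $\partial_y$. The coefficients are therefore complex numbers,
and $\omega\in N_1+N_2$.
\end{proof}

Let $T$ be the map \eqref{T}, regarded as a quadruple of formal power series.

\begin{lemma}\label{dich}
Either $\det J_T=0$ or $d=1$.
\end{lemma}

\begin{proof}
Let $F$ be the field of fractions of $\C[[x,\tilde x,y,\tilde y]]$. Let
$\sigma_1,\ldots,\sigma_4:L\to F$ be the embeddings that replace $(x,y)$ by
$$
(x,y),\qquad (x,\tilde y),\qquad (\tilde x,y),\qquad (\tilde x,\tilde y),
$$
respectively. Thus $T=(z_1,z_2,z_3,z_4)$, where $z_k=\sigma_k(x_3)$. Let $E$ be
the subfield of $F$ generated by $\sigma_1(K_3)$, $\sigma_2(K_3)$, and
$\sigma_3(K_3)$, and let $K:=\sigma_4(K_3)$.

Each $\sigma_k$ induces a map $\Omega_L\to\Omega_{F/E}$, which we denote by the
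same letter. On $K_1$ we have $\sigma_1=\sigma_2$ and $\sigma_3=\sigma_4$, and
on $K_2$ we have $\sigma_1=\sigma_3$ and $\sigma_2=\sigma_4$. Hence every
$\omega\in N_1+N_2$ satisfies
$$
\sigma_1\omega-\sigma_2\omega-\sigma_3\omega+\sigma_4\omega=0 .
$$
If $\omega$ also lies in $N_3$, then the first three terms are zero, by the
definition of $E$. By Lemma~\ref{relations}, $\sigma_4$ therefore vanishes on
all of $N_3$. It follows that in $\Omega_{F/E}$ the differential of every
element of $K$ is a multiple of $\delta z_4$. So any two elements of $K$ are
algebraically dependent over $E$.

Suppose that $\det J_T\ne0$. Then some $F$-linear combination $D$ of the four
partial derivatives satisfies
$$
Dz_1=Dz_2=Dz_3=0,\qquad Dz_4=1 .
$$
By the chain rule, $D$ vanishes on $E$ and acts on $K\subset\C((z_4))$ as
$d/dz_4$. By Lemma~\ref{const}, any two elements of $K$ are algebraically
dependent over $\C$. That is, $d=1$.
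\end{proof}

\begin{proof}[Proof of Theorem~\ref{core}]
Put $r:=\rho_x/\rho_y$, a power series with $r(0,0)\ne0$. Expanding the
determinant shows that $\det J_T=0$ is equivalent to
$$
r(x,y)\,r(\tilde x,\tilde y)=r(x,\tilde y)\,r(\tilde x,y).
$$
In this case we set $\tilde x=\tilde y=0$ and are done. By Lemma~\ref{dich}, we
may now assume that $d=1$. Then $K_i$ is the function field of a smooth
projective curve $\Gamma_i$, and $L$ is the function field of
$\Gamma_i\times\Gamma_j$ for any $i\ne j$.

Suppose that some $\Gamma_k$ has positive genus, and take a nonzero regular
1-form on it. Let $i,j$ be the other two indices. The inclusion $K_k\subset L$
gives a rational map from $\Gamma_i\times\Gamma_j$ to $\Gamma_k$, defined
outside a finite set. The pullback of our form is regular outside this set, and
hence everywhere. A regular 1-form on $\Gamma_i\times\Gamma_j$ is a sum of forms
pulled back from the two factors. We obtain an identity
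$$
f_1\,\delta x_1+f_2\,\delta x_2+f_3\,\delta x_3=0
$$
in $\Omega_L$, where $f_1\in K_1$, $f_2\in K_2$, $f_3\in K_3$ are not all zero.
Contracting with $\partial_x$ and $\partial_y$ gives $f_1=-f_3\rho_x$ and
$f_2=-f_3\rho_y$. Hence all three are nonzero, and $r=f_1/f_2$.

It remains to treat the case $K_i=\C(t_i)$ for $i=1,2,3$. Write $t_3=P/Q$, with
coprime $P,Q\in\C[t_1,t_2]$. Since $t_3$ generates $\C(t_2)(t_1)$ over
$\C(t_2)$, both $P$ and $Q$ have degree at most one in $t_1$. In the same way,
they have degree at most one in $t_2$. The quotient rule now gives
$$
\frac{\partial t_3}{\partial t_1}=\frac{b(t_2)}{Q^2},\qquad
\frac{\partial t_3}{\partial t_2}=\frac{a(t_1)}{Q^2},
$$
for nonzero polynomials $a,b$. By the chain rule,
$$
r=\frac{t_1'(x)/a(t_1(x))}{t_2'(y)/b(t_2(y))},
$$
which has the required form.
\end{proof}

\section{Smooth equivalences of linear webs}\label{sec:smooth}

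\subsection{The three fields of an equivalence}

Let $\Phi$ be as in Theorem~\ref{smooth}, and take standard coordinates at a
point $p$. The functions $x_i=v-m_iu$ are smooth, and $dx_i=dv-m_i\,du$ at $p$.
So any two of them are local coordinates. We write $x=x_1$, $y=x_2$, and
$x_3=\rho(x,y)$, and note that $\rho_x\rho_y\neq0$ at $p$.

In this subsection we replace every function by its Taylor series at $p$. This
respects algebraic operations, composition, and differentiation. Let $K_i$ be
the field generated over $\C$ by $x_i$, by the series $m_i,M_i,X_i$ in $x_i$,
and by all their derivatives.

\begin{lemma}\label{fields}
If $C_\Phi$ is not the zero form at $p$, then $K_1K_2=K_1K_3=K_2K_3$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to show that $K_3$ is contained in $L:=K_1K_2$. The
field $L$ is closed under $\partial_x$ and $\partial_y$, and by \eqref{meet} it
contains $u,v,U,V$. The Jacobian matrix of $(u,v)$ with respect to $(x,y)$ is
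invertible and has entries in $L$. Hence $L$ is also closed under $\partial_u$
and $\partial_v$, and so it contains the coefficients of $C_\Phi$.

By Lemma~\ref{cubic}(c), identity \eqref{vieta} holds near $p$, with $c_3\ne0$.
Thus $m_3\in L$. Then $L$ also contains
$$
x_3=v-m_3u,\qquad M_3=\frac{V_u+m_3V_v}{U_u+m_3U_v},\qquad X_3=V-M_3U ,
$$
where the denominator is nonzero at $p$ because the image leaf is not vertical.
Finally, derivatives with respect to $x_3$ are computed by the operator
$\rho_x^{-1}\partial_x$, which preserves $L$.
\end{proof}

\subsection{Proof of Theorem~\ref{smooth}}

Suppose that $\Phi$ is not projective. By Lemmas~\ref{cubic}(b)
and~\ref{spread}, the points where $C_\Phi$ is not the zero form are dense in
the domain.

Given local parameters $x,y,z$ for the three families, with $z=\rho(x,y)$,
consider the function
$$
\kappa:=\partial_x\partial_y\log(\rho_x/\rho_y),
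$$
where $\partial_y\log r$ stands for $r_y/r$. Changing any one of the three
parameters multiplies $\kappa$ by a nonvanishing function, so the zero set of
$\kappa$ does not depend on their choice. Let $p$ be a point where $C_\Phi$ is
not the zero form. By Lemma~\ref{fields} and Theorem~\ref{core}, the Taylor
series of $\kappa$ at $p$ is zero. By density, $\kappa$ vanishes everywhere.

Near every point we therefore have $\rho_x/\rho_y=f(x)/g(y)$, for smooth
nonvanishing functions $f,g$. Let $\varphi$ and $\psi$ be primitives of $f$ and
$g$. The differentials of $\rho$ and of $\varphi(x)+\psi(y)$ are nonzero and
proportional. Hence locally
$$
\rho(x,y)=h(\varphi(x)+\psi(y)),
$$
with $h$ smooth and $h'\neq0$. The functions $\varphi(x)$, $\psi(y)$, and
$-h^{-1}(z)$ show that the web is hexagonal, and then so is its image.
\hfill\qed

\section{Continuous equivalences of linear webs}\label{sec:cont}

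In this section $\Phi$ is an equivalence of linear 3-webs in $\R^2$, with domain
$\U$, and $\Phi$ is not projective. By Lemma~\ref{spread}, it is not projective
on any nonempty open set.

\subsection{Smoothness on an open set}

We follow a familiar pattern from the regularity theory of functional equations
(see \cite{Jar}). We first prove a Lipschitz bound, and then gain one derivative
at a time.

\begin{lemma}\label{lip}
In standard coordinates at any point $p$, the following hold near $p$. Any two
of $x_1,x_2,x_3$ are bi-Lipschitz coordinates, the functions $m_i,M_i,X_i$ are
Lipschitz in $x_i$, and $\Phi$ is bi-Lipschitz.
\end{lemma}

\begin{proof}
For some $\varepsilon>0$, the lines of the $i$th family that pass close to $p$
do not cross in the strip $|u|\le\varepsilon$. Hence $m_i$ is a Lipschitz
function of $x_i$, with constant $1/\varepsilon$. The increments between two
points satisfy
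$$
\Delta v-m_i\,\Delta u=\Delta x_i+u\,\Delta m_i ,
$$
where $m_i$ is taken at one of the points and $u$ at the other. So $x_i$ differs
from the linear function $v-m_i(0)u$ by a function whose Lipschitz constant
tends to zero as the neighborhood of $p$ shrinks. This gives the first
assertion. In the same way, $M_i$ is a Lipschitz function of $X_i$, and any two
of the $X_i$ are bi-Lipschitz coordinates near $\Phi(p)$.

In particular, along a leaf of the third family, $|\Delta x_1|$ is comparable to
$|\Delta x_2|$, and $|\Delta X_1|$ is comparable to $|\Delta X_2|$, with uniform
constants. The function $X_2$ is continuous and injective, hence monotone. By
Lebesgue's theorem it has a finite derivative at some $y_0$ close to $0$. For
any small $x$, move along the leaf of the third family through the point with
$(x_1,x_2)=(x,y_0)$. This gives
$$
\limsup_{t\to x}\left|\frac{X_1(t)-X_1(x)}{t-x}\right|=O\big(|X_2'(y_0)|\big),
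$$
uniformly in $x$. Thus $X_1$ is Lipschitz. By symmetry, so are $X_2$ and $X_3$,
and then so are the $M_i$ and $\Phi$. The same argument applies to $\Phi^{-1}$.
\end{proof}

\begin{lemma}\label{somewhere}
There is a nonempty open set on which $\Phi$ and the web are smooth.
\end{lemma}

\begin{proof}
Take standard coordinates at some point. Let $B$ be an open disc about it, so
small that Lemma~\ref{lip} holds on $B$ and that $|um_i'|\le1/2$ wherever $m_i'$
exists. A \emph{chord} is the intersection of a leaf with $B$. The chords of the
$i$th family are parameterized by the open interval $I_i:=x_i(B)$. Call a chord
\emph{special} if the restriction of $\Phi$ to it agrees with a projective map
between lines. Let $S_i\subset I_i$ be the set of parameters of special chords.

\medskip\noindent
\emph{Case 1: some $S_i$, say $S_1$, has an accumulation point in $I_i$.}
Choose four special chords close to the limiting chord. If they are close
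enough, then all four are met by the chords of the second and third families
through the points of some nonempty open set $O$. Let $s_1,\ldots,s_4$ be the
lines containing the four chords, and let $\pi_k$ be the projective map on $s_k$
given by $\Phi$. For a general line $\lambda$, put
$q_k(\lambda):=\pi_k(\lambda\cap s_k)$, and let $\Psi(\lambda)$ be the line
through $q_1(\lambda)$ and $q_2(\lambda)$. Then $\Psi$ is a birational map
between the dual planes. If $\lambda$ is $\ell_2(p)$ or $\ell_3(p)$ with
$p\in O$, then $\Psi(\lambda)$ is the line of the image leaf, and it contains
all four points $q_k(\lambda)$.

The collinearity of these four points is an algebraic condition on $\lambda$.
Suppose that it holds identically. Then $\Psi$ sends the pencil of lines through
a general point of $s_k$ into a pencil. Pencils are lines of the dual plane, and
a general $\lambda$ lies on four distinct pencils of this kind. So the cubic
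form $C_\Psi$ has four distinct roots, and $\Psi$ is projective by
Lemma~\ref{cubic}. Since $\Phi(p)=\Psi(\ell_2(p))\cap\Psi(\ell_3(p))$, the map
$\Phi$ is projective on $O$, a contradiction.

Hence the graphs of the continuous functions $m_2$ and $m_3$, over $x_2(O)$ and
$x_3(O)$, lie on an algebraic curve. After shrinking $O$, these functions are
analytic. The same holds for $M_i$ and $X_i$ with $i=2,3$, which are given by
$\Psi$. By the implicit function theorem and \eqref{meet}, $\Phi$ is analytic on
$O$. Its Jacobian does not vanish, by Lemma~\ref{lip}. Shrinking $O$ again, we
may assume that $C_\Phi$ is nowhere the zero form on $O$. Then \eqref{vieta}
shows that the first family is analytic on $O$ as well.

\medskip\noindent
\emph{Case 2: no $S_i$ has an accumulation point in $I_i$.}
By Lemma~\ref{lip}, almost everywhere in $B$ we have
$$
dv-m_i\,du=(1+um_i')\,dx_i,\qquad dV-M_i\,dU=(X_i'+UM_i')\,dx_i .
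$$
Therefore
$$
dV-M_i\,dU=g_i\,(dv-m_i\,du),\qquad\text{where}\quad
g_i:=\frac{X_i'+UM_i'}{1+um_i'} .
$$
Since $\Phi$ is bi-Lipschitz, $|g_i|$ is bounded away from zero. Up to a factor,
the three forms $dv-m_i\,du$ satisfy exactly one linear relation, with
coefficients $m_2-m_3$, $m_3-m_1$, $m_1-m_2$. Comparing it with the analogous
relation in the image, we find that $g_1$ equals
$$
G:=\frac{(M_3-M_1)(m_2-m_3)}{(M_2-M_3)(m_3-m_1)}\cdot
\frac{X_2'+UM_2'}{1+um_2'} .
$$
In the coordinates $(x,y)=(x_1,x_2)$ this says that, almost everywhere and for
some constant $c>0$,
\begin{equation}\label{linear}
X_1'(x)+U\,M_1'(x)-Gu\,m_1'(x)=G,\qquad |G|\ge c .
\end{equation}
Call $y$ \emph{typical} if $m_2,M_2,X_2$ are differentiable at $y$ and
\eqref{linear} holds for almost every $x$ with $(x,y)\in B$. Almost every $y$ is
typical. The only derivatives in $G$ are taken at $y$. So for typical $y$ the
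function $G$ is defined and continuous for all such $x$, and $|G|\ge c$.

Fix $x_0\in I_1\setminus S_1$. We claim that $1,U,Gu$ are linearly independent,
as functions of $y$ defined almost everywhere on the chord $x=x_0$. Take a
sequence of values of $x$ tending to $x_0$, for each of which \eqref{linear}
holds for almost every $y$, and along which the bounded derivatives
$X_1',M_1',m_1'$ converge. In the limit we see that on the chord $x=x_0$ the
function $G$ is a linear combination of $1,U,Gu$. Now $1$ and $U$ are
independent. So if the claim failed, then $Gu$, and hence also $G$, would be an
affine function of $U$. Then $u=Gu/G$ would be a fractional linear function of
$U$ almost everywhere on the chord, and by continuity the chord would be
special. This proves the claim.

The set $S_3$ is countable. By the claim, we can thus choose typical
$y_1,y_2,y_3$ such that the points $(x_0,y_j)$ lie in $B$, have $x_3\notin S_3$,
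and give three linearly independent vectors $(1,U,-Gu)$. For almost every $x$
near $x_0$, the equations \eqref{linear} at the three points $(x,y_j)$ then
determine $X_1',M_1',m_1'$ by Cramer's rule.

We now show by induction on $k$ that, for each $i$, the functions $m_i,M_i,X_i$
are locally of class $C^{k,1}$ on the open set $I_i\setminus S_i$. (That is,
their $k$th derivatives are locally Lipschitz.) For $k=0$ this is
Lemma~\ref{lip}. Assume it for $k$, and take $x_0,y_1,y_2,y_3$ as above. By
\eqref{meet}, the values of $u,v,U$ at $(x,y_j)$ are $C^{k,1}$ functions of $x$
near $x_0$. The same is true of $x_3$, by Lemma~\ref{lip} if $k=0$ and by the
implicit function theorem if $k\ge1$. Hence it is true of $G$. So
$X_1',M_1',m_1'$ agree almost everywhere near $x_0$ with $C^{k,1}$ functions. A
Lipschitz function is the integral of its derivative, and so $X_1,M_1,m_1$ are
$C^{k+1,1}$ near $x_0$. The other two families are treated symmetrically, which
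completes the induction.

It follows that $\Phi$ and the web are smooth at all points of $B$ with
$x_i\notin S_i$ for $i=1,2,3$. These points form a nonempty open set.
\end{proof}

\subsection{Proof of Theorem~\ref{cont}}

By Lemma~\ref{lip}, the Jacobian of $\Phi$ is nonzero wherever $\Phi$ is smooth.
Let $O$ be the set of points of $\U$ near which both $\Phi$ and the web are
real-analytic. We show that $O=\U$.

We first check that $O$ is nonempty. By Lemma~\ref{somewhere} and
Theorem~\ref{smooth}, the two webs are smooth and hexagonal on some disc and on
its image. By the theorem of Graf and Sauer, their lines lie on cubic curves, so
after shrinking the disc both webs are analytic. In a relation
$\varphi_1(x)+\varphi_2(y)+\varphi_3(\rho(x,y))=0$ we have
$\varphi_1'(x)/\varphi_2'(y)=\rho_x/\rho_y$. For an analytic web, any such
$\varphi_1,\varphi_2$ are therefore analytic. Since $\Phi$ transports a relation
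of this kind for the first web to one for the second, it is analytic on the
disc.

The following observation lets us extend analyticity along leaves. Take standard
coordinates at a point $p$, and a short vertical segment $u=u_0$ that crosses
the $i$th leaf through $p$ at a point close to $p$. Suppose that the slope $m_i$
is an analytic function of $v$ on this segment. Then $x_i=v-m_iu_0$ is analytic
on the segment, and it is bi-Lipschitz because $u_0$ is small. So $m_i$ is an
analytic function of $x_i$ near $0$. By the implicit function theorem, $x_i$ and
the $i$th family are analytic near $p$. If $\Phi$ is analytic near the segment,
then $M_i$ and $X_i$ are also analytic functions of $x_i$ near $0$.

Suppose that $O\ne\U$. Then some open disc contained in $O$ has a boundary point
$p\in\U\setminus O$. Two of the leaves through $p$, say the first two, meet this
disc arbitrarily close to $p$. By the observation and \eqref{meet}, these two
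families and $\Phi$ are analytic near $p$. Since $\Phi$ is nowhere projective,
Lemma~\ref{cubic} shows that the analytic function $c_3$ is not identically zero
near $p$. Choose a vertical segment as above, for $i=3$, on which $c_3$ is not
identically zero. By \eqref{vieta}, the slope $m_3$ is a quotient of analytic
functions on this segment. Being continuous, it is analytic there. By the
observation, the third family is analytic near $p$. Hence $p\in O$, a
contradiction.

Thus $\Phi$ is an analytic diffeomorphism, and both webs are analytic. They are
hexagonal by Theorem~\ref{smooth}. By the theorem of Graf and Sauer, the lines
of each web satisfy a cubic equation on some open set. By analyticity and
connectedness, they satisfy it everywhere. \hfill\qed

\end{document}
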